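\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\cube}{\mathbb H}
\newcommand{\Sym}{\mathbb S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\sdp}{sdp}
\DeclareMathOperator{\sos}{sos}
\DeclareMathOperator{\Cost}{Cost}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sum-of-squares approximation theory\\ and weakly exponential lower bounds\\ for semidefinite relaxations}
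\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article develops an approximation calculus for positive semidefinite matrix-valued functions on high-dimensional cubes and uses it to bound the power of general semidefinite programs (SDPs). We show that every SDP relaxation of Max-3-SAT on $N$ variables which beats the ratio $7/8$ by a constant has size at least $2^{c\sqrt{N/\log N}}$. The bound of Lee, Raghavendra, and Steurer is quasi-polynomial. More generally, every constant integrality gap for level $D$ of the sum-of-squares hierarchy for a Boolean constraint satisfaction problem extends to all SDP relaxations of size $2^{c\sqrt D}$. For the proof we introduce a cost of approximation by sums of squares, establish closure properties, and compose one quadratic map with the noise operator many times. It follows that, after a fixed amount of noise, every bounded positive semidefinite function is close to a sum of squares whose degree is polylogarithmic in the matrix size and the reciprocal of the error, and independent of the dimension. We also obtain lower bounds for the cut polytope, for random formulas, and for neural networks with certified Lipschitz constants.
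\end{abstract}

\tableofcontents

\section{Introduction}

Semidefinite programming is behind many of the best known approximation algorithms for constraint satisfaction problems (see, e.g., Goemans \& Williamson \cite{GW} and Raghavendra \cite{Rag}). These algorithms embed the $2^N$ assignments into a convex set described by one $r\times r$ positive semidefinite matrix variable, and they optimize over this set. Matrices of size $r=2^N$ give the exact optimum. A basic question is how large $r$ must be for a prescribed quality of approximation.

The standard test case is Max-3-SAT with three distinct variables per clause. A random assignment satisfies $7/8$ of the clauses on average, and H\aa stad \cite{Has} proved that it is NP-hard to improve on this ratio by a constant. One therefore expects that any SDP relaxation with a better ratio is exponentially large. The problem considered here is to prove a bound of the form $r\ge 2^{N^{\Omega(1)}}$ unconditionally and for all relaxations.

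\paragraph{Previous research}
Yannakakis \cite{Yan} related the size of linear programs to matrix factorizations. We refer to Fiorini et al.\ \cite{FMPTW} and Gouveia et al.\ \cite{GPT} for the semidefinite analogue, and to \cite{FMPTW} for exponential lower bounds on exact linear formulations of the cut polytope. For approximations of constraint satisfaction problems, Chan et al.\ \cite{CLRS} obtained quasi-polynomial lower bounds on linear programs. Kothari et al.\ \cite{KMR} improved these to $2^{N^{\Omega(1)}}$ and left the semidefinite case open. We refer to Brown-Cohen \& Raghavendra \cite{BCR} for linear programs on random instances.

For the sum-of-squares hierarchy, which is one particular family of SDPs, Grigoriev \cite{Gri} and Schoenebeck \cite{Sch} showed that a linear number of levels is needed. Lower bounds for symmetric SDPs can be found in \cite{LRST,FSP}. The work closest to ours is Lee et al.\ \cite{LRS}, which treats arbitrary SDPs. It proves the lower bound $N^{\Omega(\log N/\log\log N)}$ for beating $7/8$ on Max-3-SAT and the lower bound $2^{\Omega(N^{2/13})}$ for exact semidefinite formulations of the cut polytope. We are not aware of a bound beyond quasi-polynomial for the first problem, although we cannot rule out very recent independent work.

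\paragraph{Our result}
We prove a weakly exponential lower bound for arbitrary SDP relaxations. The following special case of the main result can be stated without further preparation.

\begin{theorem}\label{thm:intro}
For every $\eps\in(0,1)$ there exist $c>0$ and $N_0\in\N$ with the following property. Let $N\ge N_0$ and $r\in\N$ satisfy
\begin{equation}
r\le 2^{c\sqrt{N/\log N}},
\end{equation}
let $\mathcal S$ be the intersection of an affine subspace with the cone of positive semidefinite $r\times r$ matrices, and let $X_x\in\mathcal S$, $x\in\{-1,1\}^N$. For every 3-SAT formula $\varphi$ on $N$ variables let $\val_\varphi(x)$ be the fraction of its clauses which $x$ satisfies, and let $w_\varphi$ be an affine function with $w_\varphi(X_x)=\val_\varphi(x)$ for all $x$. Then there exists a formula $\varphi$ such that
\begin{equation}
\max\nolimits_{x}\val_\varphi(x)\le\tfrac78+\eps
\qquad\text{and}\qquad
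\sup\nolimits_{X\in\mathcal S}w_\varphi(X)\ge1-\eps .
\end{equation}
\end{theorem}

Theorem~\ref{thm:intro} is contained in Corollary~\ref{cor:sat}, which follows from our main result, Theorem~\ref{thm:main}. The latter applies to every Boolean constraint satisfaction problem of arity $k$. It says that an SDP of size less than
\[
\tfrac18\sqrt\eps\;2^{\sqrt{\eps D/k}/8}
\]
on $2n\lceil\log_2D\rceil$ variables is, in the worst case and up to an additive $\eps$, no stronger than level $D$ of the sum-of-squares hierarchy on $n$ variables. The method has three further consequences.
\begin{enumerate}[(i)]
\item Every semidefinite formulation of the cut polytope on $N$ vertices has size at least $2^{c\sqrt{N/\log N}}$ (Corollary~\ref{cor:cut}).
\item On a \emph{random} 3-SAT formula with linearly many clauses, every given SDP relaxation of size $2^{cN^{2/5}}$ has value close to $1$ with high probability (Corollary~\ref{cor:random}).
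\item There are $1$-Lipschitz ReLU networks of polynomial size on $\R^n$ which cannot be approximated by any ReLU network whose product of spectral norms is at most $n^{1/3-\eta}$, unless it has $2^{n^{\Omega(\eta)}}$ neurons (Theorem~\ref{thm:ann} and Corollary~\ref{cor:ann}).
\end{enumerate}
We do not reach the expected bound $2^{\Omega(N)}$. Also, for SDPs of polynomial size our argument gives level $O(\log^2N)$, whereas \cite{LRS} gives a constant level.

The method has an analogue in the approximation theory for deep networks in Beneventano et al.\ \cite{BCGJK}. There one assigns a cost to approximations and shows that compositions remain cheap if every stage has a controlled range and a controlled regularity. Here the degree of a sum of squares is the cost. The stage which we compose comes from the identity
\begin{equation}\label{eq:idea}
W=\tfrac12W^2+\tfrac12(2W-W^2).
\end{equation}
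The map $W\mapsto2W-W^2$ preserves the matrix interval $0\preceq W\preceq I$, which controls the range. After $J$ iterations, \eqref{eq:idea} expresses $W$ as a sum of squares up to the error $2^{-J}$, but the degree has doubled $J$ times. We therefore apply a small amount of noise before each stage, which restores the regularity. The degree then grows only polynomially in $J$ (Proposition~\ref{prop:sos}). The resulting series resembles Yarotsky's series for the square function \cite{Yar} (see \cite[Subsection~6.1]{BCGJK}). Without noise it is a rescaled variant of Riesz's expansion of a positive operator into squares \cite{RN}.

Section~\ref{sec:noise} collects facts on the noise operator. Section~\ref{sec:approx} introduces the cost and proves the approximation result. Section~\ref{sec:sdp} recalls relaxations and pseudo-expectations. Section~\ref{sec:main} combines these ingredients to prove the lower bounds.

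\section{Calculus of the noise semigroup}\label{sec:noise}

The material in this section is essentially known. The angle in Lemma~\ref{lem:sector} is that of Liskevich \& Perelmuter \cite{LP}. Lemma~\ref{lem:poly} is a dual form of the estimates for tail spaces in Mendel \& Naor \cite{MN} and Eskenazis \& Ivanisvili \cite{EI}, which build on Pisier \cite{Pis}. We give proofs because we need constants which stay bounded as the integrability exponent tends to $2$.

\subsection{Matrix-valued functions on the cube}

We first fix the notation.

\begin{definition}[Functions on the cube]
Let $\cube_n=\{-1,1\}^n$, with the uniform measure and the coordinatewise product, and let $\chi_S(x)=\prod_{i\in S}x_i$ for $S\subseteq[n]=\{1,\dots,n\}$. Let $\Sym^r$ be the space of real symmetric $r\times r$ matrices and $\Sym^r_+$ the cone of positive semidefinite ones. We write $|\cdot|$ for the Frobenius or Euclidean norm and $\langle\cdot,\cdot\rangle$ for its inner product, taken linear in the first argument. For $F\colon\cube_n\to\C^{r\times r}$ let
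\[
\|F\|_p=(\E|F|^p)^{1/p}\qquad\text{and}\qquad\widehat F(S)=\E[\chi_SF].
\]
We say that $F$ has degree at most $D$ if $\widehat F(S)=0$ whenever $|S|>D$.
\end{definition}

\begin{definition}[Noise operator]
For $\zeta\in\C$ let $T_\zeta F=\sum_Se^{-\zeta|S|}\widehat F(S)\chi_S$.
\end{definition}

For real $t\ge0$ we have
\begin{equation}\label{eq:avg}
(T_tF)(x)=\E[F(x\xi)],
\end{equation}
where $\xi_1,\dots,\xi_n$ are independent signs with $\mathbb P(\xi_i=-1)=(1-e^{-t})/2\le t/2$. Bonami's inequality (see, e.g., \cite[Chapters~9--10]{OD}) states for scalar $F$ and $m\in\N$ that
\begin{equation}\label{eq:bonami}
\|T_{(\ln m)/2}F\|_{m+1}\le\|F\|_2 .
\end{equation}
It extends to matrix-valued $F$, since \eqref{eq:avg} gives $|T_tF|\le T_t|F|$ pointwise.

\begin{definition}[Exponents]
For $m\in\N$ let $p_m=2+\frac2m$ and $\alpha_m=1+\frac1{m+1}$.
\end{definition}

\subsection{Complex times}

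The noise operator remains a contraction in a sector of the complex plane.

\begin{lemma}\label{lem:sector}
Let $p>2$, let $\theta=\arccos(1-2/p)$, and let $\zeta\in\C$ satisfy $|\arg\zeta|\le\theta$. Then $\|T_\zeta F\|_p\le\|F\|_p$ for all $F\colon\cube_n\to\C^{r\times r}$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:sector}]
Let $\phi(u)=|u|^{p-2}u$, and let $\Gamma\subseteq\C$ be the closed convex cone of numbers whose argument is at most $\pi/2-\theta$ in modulus. For matrices $u\neq0$ and $h$ write $\langle h,u/|u|\rangle=a+ib$. The real derivative of $\phi$ satisfies
\[
\langle h,\phi'(u)h\rangle=|u|^{p-2}\bigl(|h|^2+(p-2)a(a+ib)\bigr).
\]
The bracket has real part at least $(p-1)a^2+b^2\ge2\sqrt{p-1}\,|ab|$ and imaginary part $(p-2)ab$. Since $\cot\theta=(p-2)/(2\sqrt{p-1})$, it lies in $\Gamma$. Integration along the segment from $v$ to $u$ yields
\begin{equation}\label{eq:cone}
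\langle u-v,\phi(u)-\phi(v)\rangle\in\Gamma\qquad\text{for all }u,v.
\end{equation}
Now let $G_s=T_{s\zeta}F$, and let $x^i$ be $x$ with the $i$-th sign reversed. Then $\partial_sG_s(x)=-\frac\zeta2\sum_i(G_s(x)-G_s(x^i))$. Symmetrizing in $x$ and $x^i$ gives
\[
\partial_s\|G_s\|_p^p=-\frac p4\sum_{i=1}^n\Re\Bigl(\zeta\,\E\bigl\langle G_s(x)-G_s(x^i),\,\phi(G_s(x))-\phi(G_s(x^i))\bigr\rangle\Bigr).
\]
By \eqref{eq:cone} this is nonpositive. Hence $\|G_1\|_p\le\|G_0\|_p$, which proves Lemma~\ref{lem:sector}.
\end{proof}

\subsection{Polynomial approximations of noisy functions}

We need approximations in $L^p$ with $p>2$ because the approximating polynomials will be squared.

\begin{lemma}\label{lem:poly}
Let $m,D\in\N$, $\delta\in(0,1]$, and $F\colon\cube_n\to\Sym^r$. Then there exists $Q\colon\cube_n\to\Sym^r$ of degree at most $D$ such that
\begin{equation}
\|T_\delta F-Q\|_{p_m}\le\exp(-D\delta^{\alpha_m}/8)\,\|F\|_{p_m}.
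\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Let $p=p_m$, assume that $\|F\|_p=1$, and let
\[
\theta=\arccos(1-\tfrac2p)=\arccos(\tfrac1{m+1})\in[\tfrac\pi3,\tfrac\pi2),\qquad a=\tfrac\pi{2\theta}.
\]
Since $\arcsin v\le\frac\pi3v$ for $v\in[0,\frac12]$, we have $a-1=\theta^{-1}\arcsin(\frac1{m+1})\le\frac1{m+1}$. Thus $1<a\le\alpha_m$.

By duality there exists $G\colon\cube_n\to\Sym^r$ with $\|G\|_{p/(p-1)}\le1$ and $\widehat G(S)=0$ for $|S|\le D$ such that the $L^p$-distance of $T_\delta F$ from the functions of degree at most $D$ equals $h(\delta)$, where
\[
h(\zeta)=\E\langle T_\zeta F,G\rangle=\sum_{|S|>D}e^{-\zeta|S|}\langle\widehat F(S),\widehat G(S)\rangle .
\]
Lemma~\ref{lem:sector} and H\"older's inequality show that $|h|\le1$ on the sector $|\arg\zeta|\le\theta$. The function $h$ is $2\pi i$-periodic, and $2\tan\theta\ge2\sqrt3>\pi$. Hence $|h(\zeta)|\le1$ whenever $\Re\zeta\ge2$. As a polynomial in $e^{-\zeta}$, the function $h$ vanishes to order at least $D+1$ at zero. The Schwarz lemma therefore gives
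\begin{equation}\label{eq:schwarz}
|h(\zeta)|\le e^{-D}\qquad\text{whenever }\Re\zeta=3 .
\end{equation}

Consider $h(\zeta)\exp(D\zeta^a/8)$ on the triangle $\{|\arg\zeta|\le\theta,\ \Re\zeta\le3\}$. On the two slanted sides we have $\Re\zeta^a=0$. On the vertical side we have $|\zeta|\le3(m+1)$ and $\cos(a\arg\zeta)\le\cos(\arg\zeta)$, so that
\[
\Re\zeta^a\le|\zeta|^{a-1}\Re\zeta\le3\bigl(3(m+1)\bigr)^{1/(m+1)}\le3\sqrt6<8 .
\]
By \eqref{eq:schwarz} the function under consideration has modulus at most $1$ on the whole boundary. The maximum principle yields $|h(\delta)|\le\exp(-D\delta^a/8)$. Since $\delta^a\ge\delta^{\alpha_m}$, Lemma~\ref{lem:poly} follows.
\end{proof}

\section{Approximability by sums of squares}\label{sec:approx}

This section contains the new approximation result on which all our lower bounds rest. Following the presentation of \cite[Section~3]{BCGJK}, we define a cost, record its closure properties, estimate it for one stage, and then compose.

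\subsection{Costs for sum-of-squares approximations}

The cost of a function is the least degree at which sums of squares approximate it.

\begin{definition}[Costs]
Let $\Sigma_D$ be the set of finite sums $\sum_iQ_i^2$, where each $Q_i\colon\cube_n\to\Sym^r$ has degree at most $D$. For $m\in\N$, $F\colon\cube_n\to\Sym^r$, and $\eps\ge0$ let
\[
\Cost_m(F,\eps)=\min\bigl(\{D\in\N\colon\|F-P\|_{1+1/m}\le\eps\text{ for some }P\in\Sigma_D\}\cup\{\infty\}\bigr).
\]
\end{definition}

\begin{lemma}\label{lem:closure}
Let $F,F_1,\dots,F_J,R\colon\cube_n\to\Sym^r$, let $t,\eps\ge0$, and let $\lambda_1,\dots,\lambda_J\ge0$ have sum at most $1$. Then
\begin{enumerate}[(i)]
\item $\Cost_m(T_tF,\eps)\le\Cost_m(F,\eps)$ and
\item $\Cost_m\bigl(R+\sum_j\lambda_jF_j,\ \eps+\|R\|_{1+1/m}\bigr)\le\max_j\Cost_m(F_j,\eps)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:closure}]
The set $\Sigma_D$ is a convex cone which is invariant under the substitutions $x\mapsto x\xi$. By \eqref{eq:avg} the operator $T_t$ maps $\Sigma_D$ into itself and is a contraction on $L^{1+1/m}$. This gives (i). Item (ii) follows from the triangle inequality.
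\end{proof}

\subsection{Approximations for a single stage}

A function with bounded range has, after a little noise, a square of low cost.

\begin{lemma}\label{lem:stage}
Let $m,J\in\N$, $\delta\in(0,1]$, and let $A\colon\cube_n\to\Sym^r$ satisfy $0\preceq A\preceq I$. Then
\[
\Cost_m\bigl((T_\delta A)^2,\ 3r2^{-J}\bigr)\le\lceil8J\delta^{-\alpha_m}\rceil .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:stage}]
Let $W=T_\delta A$ and $D=\lceil8J\delta^{-\alpha_m}\rceil$. Since $|A|\le\sqrt r$, Lemma~\ref{lem:poly} provides $Q$ of degree at most $D$ such that $V=W-Q$ satisfies $\|V\|_{p_m}\le\sqrt r\,2^{-J}$. We have $W^2-Q^2=WV+VW-V^2$ and, by \eqref{eq:avg}, $0\preceq W\preceq I$. Hence $|W^2-Q^2|\le2|V|+|V|^2$. As $1+1/m=p_m/2$, we conclude that
\[
\|W^2-Q^2\|_{1+1/m}\le2\|V\|_{p_m}+\|V\|_{p_m}^2\le3r2^{-J}.
\]
This proves Lemma~\ref{lem:stage}.
\end{proof}

\subsection{Approximations by composition}

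We now compose $J$ stages. The error decays exponentially in $J$, while the cost is polynomial in $J$ and does not depend on $n$ or $r$.

\begin{prop}\label{prop:sos}
Let $m,J\in\N$, $t\in(0,1]$, and let $A\colon\cube_n\to\Sym^r$ satisfy $0\preceq A\preceq I$. Then
\begin{equation}
\Cost_m\bigl(T_tA,\ 4r2^{-J}\bigr)\le\bigl\lceil8J(J/t)^{\alpha_m}\bigr\rceil .
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:sos}]
Let $\delta=t/J$ and $A_0=A$, and define for $j\in[J]$
\[
W_j=T_\delta A_{j-1},\qquad A_j=2W_j-W_j^2=I-(I-W_j)^2 .
\]
By \eqref{eq:avg} and induction, $0\preceq W_j\preceq I$ and $0\preceq A_j\preceq I$ for all $j$. Applying $T_{(J-j)\delta}$ to the identity $T_\delta A_{j-1}=\frac12W_j^2+\frac12A_j$ gives
\[
T_{(J-j+1)\delta}A_{j-1}=\tfrac12T_{(J-j)\delta}(W_j^2)+\tfrac12T_{(J-j)\delta}A_j .
\]
We use this successively for $j=1,\dots,J$ and obtain
\begin{equation}
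T_tA=\sum_{j=1}^J2^{-j}\,T_{(J-j)\delta}(W_j^2)+2^{-J}A_J .
\end{equation}
Lemma~\ref{lem:stage}, applied to $A_{j-1}$, and Lemma~\ref{lem:closure}(i) show that each $T_{(J-j)\delta}(W_j^2)$ has cost at most $\lceil8J\delta^{-\alpha_m}\rceil$ at accuracy $3r2^{-J}$. Moreover, $|2^{-J}A_J|\le r2^{-J}$. Proposition~\ref{prop:sos} now follows from Lemma~\ref{lem:closure}(ii).
\end{proof}

\begin{cor}\label{cor:dual}
Let $m,J,D\in\N$ and $t\in(0,1]$ satisfy
\begin{equation}\label{eq:budget}
D\ge8J(J/t)^{\alpha_m}.
\end{equation}
Let $A,K\colon\cube_n\to\Sym^r$ satisfy $0\preceq A\preceq I$, and assume that $\E\tr(KQ^2)\ge0$ for all $Q\colon\cube_n\to\Sym^r$ of degree at most $D$. Then
\[
\E\tr(K\,T_tA)\ge-4r2^{-J}\|K\|_{m+1}.
\]
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:dual}]
Proposition~\ref{prop:sos} provides $P\in\Sigma_D$ with $\|T_tA-P\|_{1+1/m}\le4r2^{-J}$. By assumption $\E\tr(KP)\ge0$. H\"older's inequality with the exponents $m+1$ and $1+1/m$ gives the claim.
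\end{proof}

\section{Semidefinite relaxations}\label{sec:sdp}

This section recalls standard notions. The model of relaxations is the one studied in \cite{LRS}. Lemma~\ref{lem:factor} is the factorization theorem of \cite{FMPTW,GPT}, and Lemma~\ref{lem:scale} is a simple variant of the rescaling theorem of Bri\"et et al.\ \cite{BDP}.

\subsection{Relaxations and factorizations}

Upper bounds proved by a small relaxation give small factorizations with bounded factors.

\begin{definition}[Local objectives]
A \emph{$k$-local objective} on $\cube_n$ is a convex combination of functions $\cube_n\to[0,1]$, each of which depends on at most $k$ coordinates. A \emph{copy} on $\cube_N$ of such an objective $u$ is a function $x\mapsto u(x_{\iota(1)},\dots,x_{\iota(n)})$ with $\iota\colon[n]\to[N]$ injective.
\end{definition}

\begin{definition}[SDP relaxations]
Let $\mathcal U$ be a family of real functions on $\cube_N$. An \emph{SDP relaxation of size $r$} for $\mathcal U$ consists of the intersection $\mathcal S$ of $\Sym^r_+$ with an affine subspace, points $X_x\in\mathcal S$ for $x\in\cube_N$, and affine functions $w_u$ for $u\in\mathcal U$ such that $w_u(X_x)=u(x)$ for all $x$. Its \emph{value} at $u$ is $\sdp(u)=\sup_{X\in\mathcal S}w_u(X)$.
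\end{definition}

No symmetry or computability is assumed, and $w_u$ may depend on $u$ in any way.

\begin{lemma}\label{lem:factor}
For every SDP relaxation of size $r$ for $\mathcal U$ there exists $A\colon\cube_N\to\Sym^{r+1}_+$ with the following property. If $u\in\mathcal U$ and $b\in\R$ satisfy $\sdp(u)\le b$, then there exists $B\in\Sym^{r+1}_+$ such that $b-u(x)=\tr(A(x)B)$ for all $x$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:factor}]
Let $U\subseteq\R^r$ be the sum of the ranges of the elements of $\mathcal S$. By convexity some element of $\mathcal S$ is positive definite on $U$. The program is thus strictly feasible as a program over symmetric operators on $U$. Strong duality provides $B'\in\Sym_+^r$ with $\sdp(u)-w_u(X)=\tr(XB')$ for all $X\in\mathcal S$. The matrices $A(x)=X_x\oplus1$ and $B=B'\oplus(b-\sdp(u))$ have the required property.
\end{proof}

\begin{lemma}\label{lem:scale}
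Let $(A(x))_x$ and $(B(y))_y$ be finite families in $\Sym^r_+$ with $\tr(A(x)B(y))\le\mu$ for all $x,y$. Then they can be replaced by families in $\Sym_+^r$ with the same values $\tr(A(x)B(y))$ such that $A(x)\preceq I$ and $|B(y)|\le r\mu$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:scale}]
We may assume that some $A(x)$ is nonzero. We compress all matrices to the range of $\sum_xA(x)$, of dimension $r'\le r$, and pad with zeros at the end. Let $\bar A$ maximize the determinant on the convex hull of the $A(x)$. It is positive definite. Replacing $A(x)$ by $\bar A^{-1/2}A(x)\bar A^{-1/2}$ and $B(y)$ by $\bar A^{1/2}B(y)\bar A^{1/2}$, we may assume that $\bar A=I$. The derivative of $\log\det((1-s)I+sA(x))$ at $s=0$ is then nonpositive, so $\tr A(x)\le r'$. Furthermore, $|B(y)|\le\tr(\bar AB(y))\le\mu$. The families $A(x)/r$ and $rB(y)$ are as required.
\end{proof}

\subsection{Pseudo-expectations}

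We describe the sum-of-squares hierarchy in its dual form and quote the known lower bound for it.

\begin{definition}[Pseudo-expectations]
A \emph{pseudo-expectation of level $D$} on $\cube_n$ is a linear functional $\pE$ on the real functions of degree at most $2D$ such that $\pE[1]=1$ and $\pE[q^2]\ge0$ for all $q$ of degree at most $D$. We write $\sos_D(u)$ for the supremum of $\pE[u]$ over all such $\pE$.
\end{definition}

\begin{lemma}\label{lem:pseudo}
Let $\pE$ be a pseudo-expectation of level $D$. Then
\begin{enumerate}[(i)]
\item $|\pE[\chi_S]|\le1$ whenever $|S|\le2D$,
\item $\pE[v]\ge0$ for every $v\ge0$ which depends on at most $D$ coordinates, and
\item $\pE[u]\le1$ and $\pE[T_tu]\ge\pE[u]-kt/2$ for all $t\ge0$, $k\le D$, and $k$-local objectives $u$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pseudo}]
For (i) split $S$ into sets $U,V$ of size at most $D$ and use $2\pm2\chi_S=(\chi_U\pm\chi_V)^2$. For (ii) note that $\sqrt v$ has degree at most $D$. If $v$ takes values in $[0,1]$ and depends on at most $k$ coordinates, then \eqref{eq:avg} shows that $T_tv-v+kt/2\ge0$. Applying (ii) to this function and to $1-v$ gives (iii).
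\end{proof}

By (i) the pseudo-expectations of level $D$ form a compact set, so $\sos_D(u)$ is attained.

\begin{definition}[Random instances]
For $\Delta,n\in\N$ with $n\ge3$ draw $\Delta n$ independent triples of literals, each on three distinct uniformly random variables and with uniformly random signs. Let $u^{\mathrm{XOR}}_{\Delta,n}(z)$ be the fraction of triples with an odd number of true literals under $z\in\cube_n$. Let $u^{\mathrm{SAT}}_{\Delta,n}(z)$ be the fraction with at least one true literal.
\end{definition}

\begin{prop}\label{prop:gs}
Let $\Delta\in\N$. Then there exists $\beta\in(0,1)$ such that, with probability tending to $1$ as $n\to\infty$,
\begin{enumerate}[(i)]
\item $\sos_{\lfloor\beta n\rfloor}(u^{\mathrm{XOR}}_{\Delta,n})=\sos_{\lfloor\beta n\rfloor}(u^{\mathrm{SAT}}_{\Delta,n})=1$ and
\item $\max u^{\mathrm{XOR}}_{\Delta,n}\le\frac12+\Delta^{-1/2}$ and $\max u^{\mathrm{SAT}}_{\Delta,n}\le\frac78+\Delta^{-1/2}$.
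\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:gs}]
For $u^{\mathrm{XOR}}_{\Delta,n}$ item (i) is the theorem of Grigoriev \cite{Gri} and Schoenebeck \cite{Sch}. Each parity constraint implies its clause, so Lemma~\ref{lem:pseudo} gives (i) for $u^{\mathrm{SAT}}_{\Delta,n}$. By Hoeffding's inequality and a union bound, each inequality in (ii) fails with probability at most $2^ne^{-2n}$.
\end{proof}

\section{Lower bounds for semidefinite relaxations}\label{sec:main}

In this section we combine Corollary~\ref{cor:dual} with the factorizations of Section~\ref{sec:sdp}. This yields the main result, Theorem~\ref{thm:main}, and the consequences listed in the introduction.

\subsection{Factorizations of lifted functions}

We test a factorization against a lifted pseudo-expectation, as in \cite{LRS}. The lifting is the signed pattern matrix of Sherstov \cite{She}. Its block size $m$ makes the test function bounded in $L^{m+1}$, which lets us take the exponent $\alpha_m$ close to $1$.

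\begin{definition}[Signed selections]
Let $Y_{n,m}=[m]^n\times\cube_n$. For $y=(j,s)\in Y_{n,m}$ and $x=(x_{i,l})_{i\in[n],l\in[m]}\in\cube_{nm}$ let $\pi_y(x)=(s_ix_{i,j_i})_{i\in[n]}\in\cube_n$.
\end{definition}

\begin{prop}\label{prop:lift}
Let $m,J,D\in\N$ and $t\in(0,1]$ satisfy \eqref{eq:budget}, let $f\colon\cube_n\to[0,1]$ have degree at most $2D$, and let $G\subseteq Y_{n,m}$ have density $\gamma>0$. Assume that $A\colon\cube_{nm}\to\Sym^r_+$ and $B\colon G\to\Sym^r_+$ satisfy
\[
f(\pi_y(x))=\tr(A(x)B(y))\qquad\text{for all }x\in\cube_{nm},\ y\in G .
\]
Then every pseudo-expectation $\pE$ of level $D$ on $\cube_n$ satisfies
\begin{equation}
\pE[T_tf]\ge-4r^2\gamma^{-1/2}2^{-J}.
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
By Lemma~\ref{lem:scale} we may assume that $A\preceq I$ and $|B|\le r$. Let $B_0\colon Y_{n,m}\to\Sym^r_+$ equal $B/\gamma$ on $G$ and $0$ elsewhere. Then $\E|B_0|^2\le r^2/\gamma$ for the uniform measure on $Y_{n,m}$. Let
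\[
\psi=\sum_{|S|\le2D}\pE[\chi_S]\chi_S,\qquad K(x)=\E_y\bigl[\psi(\pi_y(x))B_0(y)\bigr].
\]
Note that $\E[\psi v]=\pE[v]$ for all $v$ of degree at most $2D$.

For fixed $y$ the point $\pi_y(x)$ is uniform on $\cube_n$, and $T_t(f\circ\pi_y)=(T_tf)\circ\pi_y$. Therefore
\begin{equation}\label{eq:value}
\E\tr(K\,T_tA)=\E_{y\in G}\,\E_x\bigl[\psi(\pi_y(x))\,(T_tf)(\pi_y(x))\bigr]=\pE[T_tf].
\end{equation}

Next let $Q\colon\cube_{nm}\to\Sym^r$ have degree at most $D$. Fix $y$ and the coordinates of $x$ which $y$ does not select. Then the entries of $B_0(y)^{1/2}Q(x)$ are functions of $\pi_y(x)$ of degree at most $D$. The positivity of $\pE$ thus gives
\begin{equation}\label{eq:positive}
\E\tr(KQ^2)=\E_y\E_x\bigl[\psi(\pi_y(x))\,|B_0(y)^{1/2}Q(x)|^2\bigr]\ge0 .
\end{equation}

It remains to estimate $K$. Let $b_S(j)=\E_s[\chi_S(s)B_0(j,s)]$. Expanding $\psi$ shows that
\[
K(x)=\sum_{|S|\le2D}\ \sum_{l\in[m]^S}m^{-|S|}\,\pE[\chi_S]\;\E\bigl[b_S(j)\,\big|\,j_S=l\bigr]\prod_{i\in S}x_{i,l_i}.
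\]
Different pairs $(S,l)$ give different monomials. Let $K'$ be defined by the same formula with $m^{-|S|/2}$ in place of $m^{-|S|}$, so that $K=T_{(\ln m)/2}K'$. Inequality \eqref{eq:bonami}, Lemma~\ref{lem:pseudo}(i), Jensen's inequality, and Parseval's identity yield
\begin{equation}\label{eq:norm}
\begin{split}
\|K\|_{m+1}^2\le\|K'\|_2^2
&\le\sum_Sm^{-|S|}\sum_{l\in[m]^S}\bigl|\E[b_S(j)\,|\,j_S=l]\bigr|^2\\
&\le\sum_S\E|b_S(j)|^2=\E|B_0|^2\le r^2/\gamma .
\end{split}
\end{equation}
Proposition~\ref{prop:lift} follows from \eqref{eq:value}, \eqref{eq:positive}, \eqref{eq:norm}, and Corollary~\ref{cor:dual}.
\end{proof}

\subsection{General relaxations and the sum-of-squares hierarchy}

A logarithmic block size in Proposition~\ref{prop:lift} gives the main result.

\begin{theorem}\label{thm:main}
Let $k,n,D,N,r\in\N$ and $\eps\in(0,1]$ satisfy $D\ge\max\{k,2\}$, $N\ge2n\lceil\log_2D\rceil$, and
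\begin{equation}\label{eq:size}
r<\tfrac18\sqrt\eps\;2^{\sqrt{\eps D/k}/8}.
\end{equation}
Let $u$ be a $k$-local objective on $\cube_n$, and consider an SDP relaxation of size $r$ for a family which contains all copies of $u$ on $\cube_N$. Then some copy $u'$ satisfies
\[
\sdp(u')>\sos_D(u)-\eps .
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=\lceil\log_2D\rceil$, $t=\eps/k$, and $J=\lfloor\sqrt{Dt}/4\rfloor$. Since $r\ge1$, assumption \eqref{eq:size} forces $J\ge1$. We have $J/t\le J^2/t\le D/16$ and $D^{1/(m+1)}\le2$. Hence
\[
8J(J/t)^{\alpha_m}\le16J^2/t\le D,
\]
which is \eqref{eq:budget}.

Let $b=\sos_D(u)-\eps$, and suppose that $\sdp(u')\le b$ for every copy $u'$. Then $f=b-u$ takes values in $[0,1]$. Label $2nm$ of the $N$ coordinates by the triples $(i,l,\sigma)\in[n]\times[m]\times\{-1,1\}$. For $x\in\cube_{nm}$ let $\bar x\in\cube_N$ have the entries $\bar x_{i,l,\sigma}=\sigma x_{i,l}$, and $1$ in all other coordinates. For $y=(j,s)\in Y_{n,m}$ let $u_y$ be the copy given by $\iota(i)=(i,j_i,s_i)$. Then
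\[
b-u_y(\bar x)=f(\pi_y(x)).
\]
By Lemma~\ref{lem:factor} the assumptions of Proposition~\ref{prop:lift} hold with $\gamma=1$ and matrices of size $r+1\le2r$.

Let $\pE$ attain $\sos_D(u)$. Lemma~\ref{lem:pseudo}(iii) shows that $\pE[T_tf]\le-\eps+kt/2=-\eps/2$. Proposition~\ref{prop:lift} therefore gives $\eps/2\le16r^22^{-J}$, and so
\[
r^2\ge\frac{\eps\,2^J}{32}\ge\frac{\eps}{64}\,2^{\sqrt{Dt}/4}.
\]
This contradicts \eqref{eq:size} and proves Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:sat}
Let $\eps\in(0,1)$. Then there exists $c>0$ such that the following hold for all sufficiently large $N$.
\begin{enumerate}[(i)]
\item Every SDP relaxation for Max-3-SAT on $N$ variables of size at most $2^{c\sqrt{N/\log N}}$ has value greater than $1-\eps$ on some instance with optimum at most $\frac78+\eps$.
\item The same is true for Max-3-XOR with $\frac12$ in place of $\frac78$.
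\end{enumerate}
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:sat}]
Let $\Delta=\lceil\eps^{-2}\rceil$, let $\beta$ be as in Proposition~\ref{prop:gs}, and let $n=\lfloor N/(2\lceil\log_2N\rceil)\rfloor$ and $D=\lfloor\beta n\rfloor$. For large $N$ that proposition provides an instance $u$ on $n$ variables with $\sos_D(u)=1$ and the stated bound on the optimum. All copies of $u$ have the same optimum. Theorem~\ref{thm:main} with $k=3$ gives the claim.
\end{proof}

\begin{cor}\label{cor:cut}
There exists $c>0$ such that the following holds for all sufficiently large $N$. If the cut polytope of the complete graph on $N+1$ vertices is an affine image of an affine section of $\Sym^r_+$, then $r\ge2^{c\sqrt{N/\log N}}$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
The polytope is affinely isomorphic to the convex hull of the vectors $((x_i)_i,(x_ix_j)_{i<j})$, $x\in\cube_N$. The assumption thus gives a relaxation of size $r$ with $\sdp(u)=\max u$ for all $u$ of degree at most $2$.

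Take a 3-XOR instance as in Proposition~\ref{prop:gs} with $\Delta=36$. Every assignment violates at least a third of its equations. For each equation $e$, say $z_iz_jz_l=b_e$, introduce a variable $v_e\in\{-1,1\}$ and let
\[
q_e=(z_i+z_j+z_l-b_e-2v_e)^2\in[0,36].
\]
If $z$ violates $e$, then $q_e\ge4$. There is a sign $v_e(z)$, depending only on $z_i,z_j,z_l$, for which $q_e=0$ whenever $z$ satisfies $e$. Let $u$ be the average of the functions $1-q_e/36$. It is a $4$-local objective of degree $2$ on $37n$ variables, and $\max u\le1-\frac1{27}$.

Let $\pE$ be a pseudo-expectation of level $\lfloor\beta n\rfloor$ under which the 3-XOR instance has value $1$. Then $P\mapsto\pE[P(z,v(z))]$ is a pseudo-expectation of level $D=\lfloor\beta n/3\rfloor$. Since $q_e(z,v_e(z))$ lies between $0$ and $36$ times the indicator that $e$ is violated, Lemma~\ref{lem:pseudo} shows that $\sos_D(u)=1$. Now take $n=\lfloor N/(74\lceil\log_2N\rceil)\rfloor$, $k=4$, and $\eps=\frac1{27}$. The conclusion of Theorem~\ref{thm:main} fails for our relaxation, so \eqref{eq:size} must fail. This proves Corollary~\ref{cor:cut}.
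\end{proof}

\subsection{Random instances}

Block size $m=1$ only changes the signs of the variables, and this preserves the law of a random instance.

\begin{cor}\label{cor:random}
Let $\Delta\in\N$ and $\eps\in(0,1)$. Then there exists $c>0$ such that every sequence of SDP relaxations for Max-3-SAT on $N$ variables of size at most $2^{cN^{2/5}}$ satisfies
\[
\lim_{N\to\infty}\mathbb P\bigl(\sdp(u^{\mathrm{SAT}}_{\Delta,N})>1-\eps\bigr)=1 .
\]
The same holds for Max-3-XOR and $u^{\mathrm{XOR}}_{\Delta,N}$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Let $\beta$ be as in Proposition~\ref{prop:gs}, and let $D=\lfloor\beta N\rfloor$, $t=\eps/3$, and $J=\lfloor(Dt^{3/2}/8)^{2/5}\rfloor$. For large $N$ we have $J\ge1$, and \eqref{eq:budget} holds with $m=1$. Fix an instance $u$ with $\sos_D(u)=1$, write $u^s(x)=u(sx)$, and let $\gamma$ be the density of
\[
G=\{s\in\cube_N\colon\sdp(u^s)\le1-\eps\}.
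\]
If $\gamma>0$, we apply Lemma~\ref{lem:factor}, Lemma~\ref{lem:pseudo}(iii), and Proposition~\ref{prop:lift} to $f=1-\eps-u$. For a relaxation of size $r$ this gives $\eps/2\le16r^2\gamma^{-1/2}2^{-J}$. Hence $\gamma\le(32r^2/\eps)^24^{-J}$ in all cases.

Now let $u$ be the random instance, and let $s$ be uniform and independent of $u$. Then $u^s$ has the same law as $u$, so
\[
\mathbb P\bigl(\sdp(u)\le1-\eps\bigr)\le\mathbb P\bigl(\sos_D(u)<1\bigr)+(32r^2/\eps)^24^{-J}.
\]
For small $c$ both terms tend to zero, which proves Corollary~\ref{cor:random}.
\end{proof}

\subsection{Neural networks with certified Lipschitz constants}

The cost in \cite{BCGJK} constrains the true Lipschitz constant of a network. In applications one usually needs a certified bound, such as the product of the spectral norms of the weights. Anil et al.\ \cite{ALG} asked whether networks constrained in this way can approximate all $1$-Lipschitz functions. Goujon \cite{Gou} and Murari et al.\ \cite{MFS} recently proved such universality theorems. We show that certification can cost exponentially many neurons even when the target is itself a small $1$-Lipschitz network, and even when the certified constant may be polynomially large. The test function in the proof is a pseudo-calibration in the sense of Barak et al.\ \cite{BHKKMP}. For a different link between networks and extended formulations we refer to Hertrich \& Loho \cite{HL}.

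\begin{definition}[Semidefinite Lipschitz certificates]
A function $g\colon\cube_n\to\R$ has a \emph{certificate of size $r$ for the Lipschitz bound $L$} if there exist $A,B\colon\cube_n\to\Sym^r_+$ such that for all $x,y\in\cube_n$
\[
L^2|x-y|^2-(g(x)-g(y))^2=\tr(A(x)B(y)).
\]
\end{definition}

\begin{theorem}\label{thm:ann}
There exist functions $f_n\colon\R^n\to\R$, for $n=s2^s$ with $s\ge4$, such that
\begin{enumerate}[(i)]
\item $f_n$ is $1$-Lipschitz for the Euclidean norm and is realized by a ReLU network with $n^{O(1)}$ parameters, and
\item for every $\eta\in(0,\frac13)$ and all sufficiently large $n$ the following holds. If $|g-f_n|\le1$ on $\cube_n$ and $g$ has a certificate of size $r$ for a Lipschitz bound $L\in[1,n^{1/3-\eta}]$, then $r\ge2^{n^\eta}$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
Let $q=2^s$. Let $C\subseteq\cube_n$ be the Reed--Solomon code of length $q$ and dimension $q/2$ over $\mathbb F_q$, with each symbol written as $s$ signs. Then $|C|=2^{n/2}$, any $q/2$ coordinates of a uniform element of $C$ are independent and uniform, and $q/4$ errors can be corrected in polynomial time (see, e.g., \cite{MS}). Let $\dist_1$ denote the $\ell^1$-distance, and let
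\[
f_n(x)=n^{-1/2}\max\{0,\ q/8-\dist_1(x,C)\},\qquad H=\frac q{8\sqrt n}=\frac{\sqrt n}{8s}.
\]

We first prove (i). The function $f_n$ is $1$-Lipschitz because $|\cdot|_1\le\sqrt n\,|\cdot|$. Simulating a decoding circuit gate by gate gives a ReLU network $\Psi\colon\R^n\to\R^n$ of polynomial size which maps $\cube_n$ into $C$ and corrects $q/4$ errors. Let $\Lambda$ be a Lipschitz constant of $\Psi$ for the $\ell^1$-norm. Choose disjoint nonempty open intervals $I_0,\dots,I_n\subseteq(-\frac12,\frac12)$. Let $\rho_j$ act on each coordinate as the continuous ramp which is $-1$ to the left of $I_j$, affine on $I_j$, and $1$ to the right of $I_j$. Let
\[
d_j(x)=|x-\Psi(\rho_j(x))|_1+\Lambda\bigl(n-|\rho_j(x)|_1\bigr).
\]
Since $n-|\rho_j(x)|_1=\dist_1(\rho_j(x),\cube_n)$, we always have $d_j(x)\ge\dist_1(x,C)$. Suppose that $\dist_1(x,C)<q/8$, and choose $j$ such that $I_j$ contains no coordinate of $x$. Then $\rho_j(x)\in\cube_n$ differs from a nearest codeword to $x$ in fewer than $q/4$ coordinates, so $d_j(x)=\dist_1(x,C)$. Consequently
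\[
f_n=n^{-1/2}\max\{0,\ q/8-d_0,\ \dots,\ q/8-d_n\}.
\]
The networks for clipping, parallelization, composition, and maxima in \cite[Sections~2 and~5]{BCGJK} now give (i).

We turn to (ii), and we assume that $n$ is so large that $H\ge4$. Let $G=\{x\in\cube_n\colon f_n(x)=0\}$. Its complement has density at most $2^{-n/2}(n+1)^{q/16}\le\frac12$. For $x\in G$ and $y\in C$ we have
\[
g(y)-g(x)=\tfrac H2+a(x)+b(y),\quad\text{where}\quad a(x)=\tfrac H4-g(x)\ge0,\quad b(y)=g(y)-\tfrac{3H}4\ge0 .
\]
We add the three terms $Ha+a^2$, $Hb+b^2$, and $2ab$ to the certificate. Each is a product of a nonnegative function of $x$ and a nonnegative function of $y$. This gives matrices of size $R=r+3$ with
\[
M(x,y):=L^2|x-y|^2-H^2/4=\tr(A(x)B(y))\qquad(x\in G,\ y\in C).
\]
By Lemma~\ref{lem:scale} we may assume that $0\preceq A\preceq I$, $B\succeq0$, and $|B|\le4nL^2R$. We extend $A$ by zero to $\cube_n$. Let $D=q/8$, $t=H^2/(16nL^2)=(32sL)^{-2}$, and
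\[
K=\sum_{|S|\le2D}\E_{y\in C}[\chi_S(y)B(y)]\,\chi_S .
\]
The characters of degree at most $2D$ are orthonormal on $C$, so Bessel's inequality gives $\|K\|_2\le4nL^2R$. For $Q$ of degree at most $D$ we have $\E\tr(KQ^2)=\E_{y\in C}\tr(B(y)Q(y)^2)\ge0$. With $\kappa=\sum_{|S|\le2D}e^{-t|S|}\chi_S$ we also have
\[
\E\tr(K\,T_tA)=\E_x\Bigl[\mathbf 1_G(x)\,\E_{y\in C}\bigl[\kappa(xy)M(x,y)\bigr]\Bigr].
\]
The inner integrand has degree at most $2D+1\le q/2$ in $y$. Its average over $C$ therefore equals its average over $\cube_n$, which is $2nL^2(1-e^{-t})-H^2/4\le-H^2/8$.

Let $J=\lfloor(Dt^{3/2}/8)^{2/5}\rfloor$. Since $Dt^{3/2}=2^{-18}n/(s^4L^3)$, we have $J\ge n^{1.1\eta}$ for large $n$. Corollary~\ref{cor:dual} with $m=1$ yields $H^2/16\le16nL^2R^22^{-J}$, that is, $R^2\ge2^Jt/16$. This implies (ii) and finishes the proof of Theorem~\ref{thm:ann}.
\end{proof}

\begin{cor}\label{cor:ann}
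Let $\eta\in(0,\frac13)$, and let $n=s2^s$ be sufficiently large. Let $g$ be realized by a feed-forward ReLU network with $\nu$ hidden neurons for which the product of the spectral norms of the weight matrices is at most $n^{1/3-\eta}$. If $|g-f_n|\le1$ on $\cube_n$, then $2n+6\nu\ge2^{n^\eta}$.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{cor:ann}]
Let $L=n^{1/3-\eta}$. By positive homogeneity $g/L$ is realized by a network of the same shape whose weights have spectral norm at most $1$. The quantity $|x-y|^2-(g(x)-g(y))^2/L^2$ is the sum of the decreases of the squared distance over the layers of this network.

An affine layer with weight matrix $W$ and input $v$ contributes $|(I-W^{\mathsf T}W)^{1/2}(v(x)-v(y))|^2$. Together these layers contribute $n+\nu$ terms of the form $(a(x)-a(y))^2$. A neuron with input $h=h^+-h^-$ contributes
\[
(h^-(x)-h^-(y))^2+2h^+(x)h^-(y)+2h^-(x)h^+(y).
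\]
Each square factorizes through $\Sym^2_+$ and each product through $\Sym^1_+$. The direct sum is a certificate of size $2n+6\nu$, and Theorem~\ref{thm:ann} gives the claim.
\end{proof}

\end{document}
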